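# The circular law for band matrices and symmetric variance profiles without a density assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=(\sqrt{s_{ij}}\,\xi_{ij})$ be an $N\times N$ matrix, where the $\xi_{ij}$ are iid with mean zero and variance one. With no further assumption on the entries, we prove the circular law for every symmetric doubly stochastic profile with $\max s_{ij}=o(1/\log N)$. The same holds for nonsymmetric doubly stochastic profiles that contain a diagonal band. For periodic band matrices with Bernoulli entries, or any finitely supported entry law, we prove the circular law whenever the bandwidth tends to infinity. The best previous bandwidth for Bernoulli scalar bands was about $N^{0.92}$. The main tool is a comparison inequality that bounds small-ball probabilities of the determinant by those of a matrix with sparse Gaussian noise.

## 1. Introduction

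Throughout, $\xi$ is a fixed complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and $S=(s_{ij})$ is a deterministic nonnegative $N\times N$ matrix. We set
$$X_{ij}=\sqrt{s_{ij}}\,\xi_{ij},$$
where the $\xi_{ij}$ are independent copies of $\xi$. The *circular law* holds if the empirical eigenvalue measure $\mu_X$ converges weakly to the uniform measure on the unit disk. The logarithmic potential of that measure is
$$U(z)=\tfrac12(|z|^2-1)\quad(|z|\le1),\qquad U(z)=\log|z|\quad(|z|>1).$$

### 1.1 Earlier work

For $s_{ij}=1/N$, Tao and Vu [TV] proved the circular law for every $\xi$. One wants the same universality for sparse doubly stochastic profiles, with $s_{ij}\le 1/W$ and $W\ll N$, and above all for band matrices. See Problems 8 and 9 in Tikhomirov's ICM survey [Ti].

For entry laws with some continuity the problem is solved. After work including [JJLO, H1, H2], Han and Song [HS] proved the circular law for every doubly stochastic profile with $W\to\infty$, provided that
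$$\int_0^1\sup_a\mathbb P(|\xi-a|\le r)\,\frac{dr}{r}<\infty .$$
This condition excludes atoms, and atoms are a real obstruction. For each $\alpha<1/3$, Han and Song construct doubly stochastic profiles with $W\ge N^\alpha$ for which a three-valued $\xi$ gives $\mu_X\to\delta_0$.

For laws with atoms, the best results on band profiles are due to Han. Both assume that $\xi$ is real and subgaussian.

* For periodic scalar bands with a flat core, [H1] requires $W\ge N^\gamma$, where $\gamma>0.9206\ldots$ in the best case.
* For periodic block tridiagonal matrices made of full iid blocks, [H2, Theorem 2.8] requires $W/\log N\to\infty$.

Bernoulli scalar bands at general growing bandwidth are stated as an open problem in [H1] and [H2]. The latter also lists general non-block profiles and sublogarithmic block bands as open.

### 1.2 Results

Fix $c_0\in(0,1]$.

**Theorem 1.** *Let $S$ be doubly stochastic, with $s_{ij}\le1/W$ and $W/\log N\to\infty$. Assume one of the following:*

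* *(a) $S$ is symmetric;*
* *(b) $s_{ij}\ge c_0/W$ whenever $|i-j|\le c_0W$.*

*Then, for every $\xi$ and every $z\neq0$, we have $N^{-1}\log|\det(X-z)|\to U(z)$ almost surely. The circular law holds almost surely.*

In (a) only the variances are symmetric; $X_{ij}$ and $X_{ji}$ are independent. No connectivity or geometry is assumed. The theorem covers independent signs on the oriented edges of any $d$-regular graph with $d/\log N\to\infty$, and band matrices on tori of every dimension. Part (b) covers all the strip profiles of [H1, Part II]. By the example of Han and Song, some hypothesis such as (a) or (b) is necessary.

In one dimension we can go below $\log N$. Write $|i-j|_N$ for cyclic distance and $\log^-x=\max(-\log x,0)$.

**Theorem 2.** *Let $w\to\infty$ with $2w+1\le N$. Let $S$ be symmetric and doubly stochastic, with $s_{ij}\le 1/(c_0w)$, with $s_{ij}=0$ for $|i-j|_N>w$, and with $s_{ij}\ge c_0/w$ for $|i-j|_N\le c_0w$. The circular law holds in probability in each of these cases:*

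* *(i) $w/\log\log N\to\infty$;*
* *(ii) $\mathbb P(\xi=0)>0$;*
* *(iii) $\mathbb E\log^-|\xi|<\infty$, and $s_{ij}\ge c_0/w$ for all $|i-j|_N\le w$.*

For the flat periodic band, every finitely supported law falls under (ii) or (iii). In particular, **Bernoulli band matrices obey the circular law whenever $w\to\infty$**. Case (i) includes the block tridiagonal model.

Both theorems rest on the following estimate.

**Theorem 3.** *Fix $\xi$, $c_0$, $z\ne0$ and $\varepsilon>0$. There is $c>0$ with the following property. Suppose that $N\ge2$, $s_{ij}\le1/W$, $W\ge c^{-1}\log N$, and that one of the following holds:*

* *(a) $S$ is symmetric with row sums at most $1$, $\sum_{i,j}s_{ij}\ge(1-c)N$, and $S\ge c_0S^0$ entrywise for some symmetric doubly stochastic $S^0$;*
* *(b) $S$ is doubly stochastic, and $s_{ij}\ge c_0/W$ whenever $|i-j|\le c_0W$.*

*Then*
$$\mathbb P\big(\log|\det(X-z)|\le N(U(z)-\varepsilon)\big)\le e^{-cW}.$$

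We do not know whether $W\to\infty$ suffices in Theorem 1, or whether Theorem 2 holds without any of (i)–(iii).

### 1.3 Method

We use no least singular value estimate. The proof of Theorem 3 has three parts.

Section 2 shows that one may add Gaussian noise to a small random set of entries, at the price of thinning a small random set of rows and columns. Comparison with a thinned row goes back to Kahn, Komlós and Szemerédi [KKS], and rests on inequalities of the type proved by Kesten [Ke] and Halász [Ha]. Hunter, Kwan and Sauermann [HKS] used it for the permanent. Our addition is that the gain from thinning pays for continuous noise, while most entries are kept.

Section 3 bounds the noisy determinant from below by an infimum of regularized determinants over diagonal scalings. This uses Gurvits's capacity method, in the form developed in [AO, SV].

Section 4 shows that no scaling lowers the regularized determinant much. For bounded scalings we compare the determinant with its mean, which is a permanent, as in [FRZ, HS]. Unbounded scalings are the difficulty, and they are where (a) or (b) is used.

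Section 6 joins short segments of a band, following the separator and transfer matrix viewpoints of [H1, H2].

### 1.4 Notation and quoted results

We write $x^\pm=\max(\pm x,0)$, and $s(\mathcal A)=\sum_{(i,j)\in\mathcal A}s_{ij}$ for a set $\mathcal A$ of positions. Gaussian variables are centered and circular complex. Besides textbook facts, we use three results.

**(T1)** (Talagrand [Ta].) If $\zeta_1,\dots,\zeta_n$ are independent with $|\zeta_i|\le1$, and $F:\mathbb C^n\to\mathbb R$ is convex and $1$-Lipschitz, then $\mathbb P(|F-\mathbb EF|\ge t)\le Ce^{-ct^2}$.

**(T2)** (Lieb–Sokal [LS]; see [Wa].) A real polynomial is *stable* if it does not vanish when all variables have positive imaginary part. The stable polynomials, together with $0$, are closed under fixing a variable at a real value, and under the operator $1-u\,\partial_x\partial_y$ for $u\ge0$.

**(T3)** (Schrijver, Gurvits; see [GS].) If $A$ is nonnegative and $f$ is doubly stochastic, then
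$$\log\operatorname{per}A\ge\sum_{i,j}\Big[f_{ij}\log\frac{A_{ij}}{f_{ij}}+(1-f_{ij})\log(1-f_{ij})\Big].$$

## 2. Adding Gaussian noise

Put $\rho(x)=1-e^{-|x|^2}$ for $x\in\mathbb C$. For a random variable $\zeta$, let $\tilde\zeta$ be the difference of two independent copies of $\zeta$.

**Lemma 2.1.** *Let $\delta>0$ be smaller than an absolute constant, and put $\kappa=\delta^4$. Let $\zeta_1,\dots,\zeta_n$ be independent complex random variables, and set*
$$\zeta=\sum_j\zeta_j,\qquad \zeta^\flat=\sum_j\beta_j\tilde\zeta_j,\qquad m=\sum_j\mathbb E\rho(\tilde\zeta_j),$$
*where the $\beta_j$ are independent Bernoulli$(\kappa)$ variables. Let $Z$ be symmetric and independent of $\zeta$, with*
$$\mathbb E\rho(Z)\le\delta\kappa\,\big(m+\mathbb E\rho(\zeta)\big).\tag{2.1}$$
*Then*
$$\mathbb Ee^{-|\zeta|^2}\le(1-\delta)\,\mathbb Ee^{-|\zeta+Z|^2}+\delta\,\mathbb Ee^{-|\zeta^\flat|^2}.\tag{2.2}$$

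*Proof.* Let $\gamma$ be the probability measure on $\mathbb R^2=\mathbb C$ with density proportional to $e^{-|t|^2/4}$. Then $e^{-|x|^2}=\int e^{i\langle t,x\rangle}d\gamma(t)$. All integrals below are with respect to $\gamma$.

Let $\varphi,\varphi^\flat,\psi$ be the characteristic functions of $\zeta,\zeta^\flat,Z$. Put
$$F_j(t)=\mathbb E\big(1-\cos\langle t,\tilde\zeta_j\rangle\big)\in[0,1],\qquad F=\sum_jF_j.$$
Then
$$|\varphi|=\prod_j(1-F_j)^{1/2}\le e^{-F/2},\qquad\varphi^\flat=\prod_j(1-\kappa F_j)\ge e^{-2\kappa F},\qquad\int F=m.$$

*Case 1: $m\le\delta^{-3}$.* Inequality (2.2) is equivalent to
$$(1-\delta)\int\varphi\,(1-\psi)\le\delta\int(\varphi^\flat-\varphi).$$
The left side is at most $\mathbb E\rho(Z)$. The right side is at least $\delta(\mathbb E\rho(\zeta)-2\kappa m)$.

Since $1-\cos\langle t,x\rangle\le(4+|t|^2)\rho(x)$, we have $\int F^2\le Cm^2$. The Paley–Zygmund inequality gives
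$$\mathbb E\rho(\zeta)\ge\int(1-e^{-F/2})\ge c\min(1,m)\ge c\delta^3m.$$
For small $\delta$ this implies $\mathbb E\rho(\zeta)-2\kappa m\ge\kappa(m+\mathbb E\rho(\zeta))$. So (2.1) gives (2.2).

*Case 2: $m>\delta^{-3}$.* We show that $\int|\varphi|\le\delta\int\varphi^\flat$, which implies (2.2).

Since $F(t)=\frac12\sum_j\mathbb E|1-e^{i\langle t,\tilde\zeta_j\rangle}|^2$, the function $\sqrt F$ is even, continuous and subadditive. Hence $F(t)\le\lceil|t|\rceil^2\max_{|t'|\le1}F(t')$. Integrating, we find $t_0$ with $|t_0|\le1$ and $F(t_0)\ge m/10$.

Put $u=4\log(2/\delta)$, $k=\lceil8/\delta\rceil$ and $\Omega=\{F\le u\}$. For small $\delta$ we have $m/10\ge9k^2u$. So the segment $[0,t_0]$ contains points $t_1,\dots,t_k$ with $\sqrt{F(t_l)}=3l\sqrt u$.

By subadditivity the sets $\Omega+t_l$ are disjoint. On each of them $\varphi^\flat\ge e^{-32\kappa k^2u}\ge\frac12$. Since $\Omega=-\Omega$ and $|t_l|\le 1$, we also have $\gamma(\Omega+t_l)\ge e^{-1/4}\gamma(\Omega)$. Therefore $\int\varphi^\flat\ge k\gamma(\Omega)/4$, and
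$$\int_\Omega|\varphi|\le\gamma(\Omega)\le\frac\delta2\int\varphi^\flat.$$
Outside $\Omega$ we have $|\varphi|\le e^{-u/4}e^{-F/4}\le\frac\delta2\varphi^\flat$. Adding the two bounds finishes the proof. ∎

**Proposition 2.2.** *Let $S$ be any nonnegative profile, and let $Y=A+X$ with $A$ deterministic. Put $t_{ij}=s_{ij}$; if $A=-zI$, one may instead put $t_{ij}=s_{ij}+|z|^2\mathbf 1_{i=j}$. Let $\delta\le\delta_0(\xi)$ and $q=\delta^{10}$.*

*On an extension of the probability space there are a random set $L\subset[N]$, variables $\omega_{ij}$, and random matrices $Y^\sharp,v,G$ with these properties.*

1. *The set $L$ contains each index independently with probability $\lambda=1-(1-\delta)^2$. The $\omega_{ij}$ are iid Bernoulli$(q)$ and independent of $L$.*
2. *$Y^\sharp_{ij}=Y_{ij}$ whenever $i,j\notin L$.*
3. *Given $(Y,Y^\sharp,L,\omega,v)$, the entries of $G$ are independent Gaussians with variances $v_{ij}$. Moreover $v_{ij}\ge t_{ij}$ on*
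$$\mathcal E=\{(i,j):\omega_{ij}=1\}\setminus(L\times L).$$
4. *For every $T>0$,*
$$\mathbb Ee^{-|\det Y|^2/T}\le\mathbb Ee^{-|\det(Y^\sharp+G)|^2/T}.$$

*Proof.* Let $g$ be a standard Gaussian. We use three elementary facts.

* $\mathbb E\rho(ag)\le\rho(a)\le C\,\mathbb E\rho(a\tilde\xi)$ for all $a\in\mathbb C$. The first bound is Jensen's inequality. The second holds because $\mathbb P(|\tilde\xi|\ge1)>0$.
* $\rho(x+y)\le2\rho(x)+2\rho(y)$.
* $\mathbb E\rho(\sum Z_j)\le\sum\mathbb E\rho(Z_j)$ for independent $Z_j$ whose characteristic functions take values in $[0,1]$.

Let $L_1,L_2$ be independent sets, each containing every index independently with probability $\delta$. Put $L=L_1\cup L_2$. Take independent arrays: $\beta,\beta'$ of Bernoulli$(\kappa)$ variables, $\epsilon$ of Bernoulli$(\delta^6)$ variables, $\epsilon'$ of Bernoulli$(q)$ variables, and $g,g'$ of standard Gaussians.

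*Rows.* With $Y'$ an independent copy of $Y$, define
$$H_{ij}=\begin{cases}Y_{ij}+\epsilon_{ij}\sqrt{t_{ij}}\,g_{ij},&i\notin L_1,\\ \beta_{ij}(Y_{ij}-Y'_{ij}),&i\in L_1.\end{cases}$$
Replace the rows of $Y$ by those of $H$ one at a time. Given the other rows, the determinant divided by $\sqrt T$ has the form $\zeta=\sum_ja_jY_{ij}$. We apply Lemma 2.1 with $Z=\sum_ja_j\epsilon_{ij}\sqrt{t_{ij}}\,g_{ij}$.

The first fact gives $\sum_j\rho(a_j\sqrt{s_{ij}})\le Cm$. If $A=-zI$, the second fact and Jensen's inequality also give
$$\rho(za_i)\le2\mathbb E\rho(\zeta)+2\mathbb E\rho\Big(\sum_ja_jX_{ij}\Big)\le2\mathbb E\rho(\zeta)+2\sum_j\rho(a_j\sqrt{s_{ij}}).$$
So $\mathbb E\rho(Z)\le C\delta^6(m+\mathbb E\rho(\zeta))$, and (2.1) holds for small $\delta$. Thus $\mathbb Ee^{-|\det Y|^2/T}\le\mathbb Ee^{-|\det H|^2/T}$.

*Columns.* Condition on $L_1$. The entries of $H$ are then independent. With $H'$ a conditionally independent copy of $H$, define
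$$H^{(2)}_{ij}=\begin{cases}H_{ij}+\epsilon'_{ij}\sqrt{s_{ij}}\,g'_{ij},&j\notin L_2,\\ \beta'_{ij}(H_{ij}-H'_{ij}),&j\in L_2.\end{cases}$$
If $\tilde Y_{ij}$ has characteristic function $1-F$, then that of $\tilde H_{ij}$ is at most $1-\kappa F$, for either type of row. Hence
$$\mathbb E\rho(a\tilde H_{ij})\ge c\kappa\,\rho(a\sqrt{s_{ij}}).$$
Since $q\le c\delta\kappa^2$ for small $\delta$, condition (2.1) holds for each column. Replacing the columns one at a time gives $\mathbb Ee^{-|\det H|^2/T}\le\mathbb Ee^{-|\det H^{(2)}|^2/T}$.

Let $G$ collect the terms of $H^{(2)}$ that contain $g$ or $g'$, and put $Y^\sharp=H^{(2)}-G$. Set $\omega_{ij}=\epsilon_{ij}\beta'_{ij}$ for $i\notin L_1$, and $\omega_{ij}=\epsilon'_{ij}$ for $i\in L_1$. Since $\delta^6\kappa=q$, properties 1–4 follow. ∎

## 3. Determinants with Gaussian noise

A *matching* $M$ is a set of positions in distinct rows and columns. For an $N\times N$ matrix $B$, let $B^{(M)}$ be $B$ with those rows and columns deleted. The empty determinant is $1$. For $x,y\in(0,\infty)^N$ put
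$$P_B(x,y)=\sum_{|I|=|J|}\ \prod_{i\in I}x_i\prod_{j\in J}y_j\ |\det B_{I^c,J^c}|^2.$$

**Proposition 3.1.** *Let $B$ be deterministic, and let $G$ have independent Gaussian entries with variances $v_{ij}\ge0$. Let $0<\theta\le\frac14$ and $K\ge1$. Put*
$$\eta^2=\frac{\theta^3}{4eK},\qquad u_{ij}=\frac{\theta v_{ij}}4,\qquad\mathcal Z=\sum_M|\det B^{(M)}|^2\prod_{(i,j)\in M}u_{ij}.$$
*Then, with an absolute constant $C$,*
$$\big(\mathbb E|\det(B+G)|^{-2\theta}\big)^{-1/\theta}\ge e^{-C\theta N}\mathcal Z,\tag{3.1}$$
*and*
$$\log\mathcal Z\ge\inf_{h,k\in\mathbb R^N}\Big\{\log P_B(\eta e^{h},\eta e^{-k})+K\sum_{i,j}v_{ij}(h_i-k_j)^-\Big\}-2\theta N.\tag{3.2}$$

*Proof of (3.1).* For $V\ge0$ write $\|V\|=(\mathbb EV^{-\theta})^{-1/\theta}$. The reverse Minkowski inequality says that $\|V+V'\|\ge\|V\|+\|V'\|$.

For $0\le r\le1$, Parseval's identity gives
$$\frac1{2\pi}\int_0^{2\pi}|1+re^{i\phi}|^{-2\theta}d\phi=\sum_{n\ge0}\binom{-\theta}{n}^2r^{2n}\le1+C\theta^2.$$
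Also $\mathbb E|g|^{-2\theta}=\Gamma(1-\theta)\le4^\theta$. Averaging first over the phase of $g$, we get, for $a\in\mathbb C$ and $\sigma\ge0$,
$$\big\||a+\sigma g|^2\big\|\ge e^{-C\theta}\max(|a|^2,\sigma^2/4)\ge e^{-C'\theta}\big(|a|^2+\theta\sigma^2/4\big).$$

Let $G_{>l}$ be $G$ with its first $l$ rows set to zero, and put
$$V_l=\sum_{M\subset[l]\times[N]}|\det(B+G_{>l})^{(M)}|^2\prod_{(i,j)\in M}u_{ij}.$$
Each determinant in $V_{l-1}$ is affine in row $l$ of $G$. Taking $\|\cdot\|$ over that row only, the inequalities above give $\|V_{l-1}\|\ge e^{-C'\theta}V_l$. Now iterate from $V_0=|\det(B+G)|^2$ to $V_N=\mathcal Z$.

*Proof of (3.2).* The polynomial
$$(-1)^NP_B(x,-y)=\det\begin{pmatrix}\operatorname{diag}x&B\\B^*&\operatorname{diag}y\end{pmatrix}$$
is stable, because a matrix with positive definite imaginary part is invertible.

Substitute $x_i=\sum_jx_{ij}$ and $y_j=\sum_iy_{ij}$ in $P_B$. The resulting polynomial $f$ is *admissible*: it is multi-affine, it has nonnegative coefficients, and $f(x,-y)$ is stable or zero.

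For one position $(i,j)$ write $f=a+bx_{ij}+cy_{ij}+dx_{ij}y_{ij}$. By (T2), the contraction $a+u_{ij}d$ is admissible in the remaining variables. Contracting all positions turns $f$ into $\mathcal Z$.

Fix positive values of the remaining variables. Then $a+bx-cy-dxy$ is stable or zero, which forces $bc\le ad$. Hence, for $0<\alpha<1$,
$$\inf_{x,y>0}\frac{a+bx+cy+dxy}{(xy)^\alpha}\le\inf_{t>0}\frac{(\sqrt a+t\sqrt d)^2}{t^{2\alpha}}=\frac{a^{1-\alpha}d^\alpha}{\alpha^{2\alpha}(1-\alpha)^{2(1-\alpha)}}.$$
The weighted AM–GM inequality and $(1-\alpha)^{1-\alpha}\ge e^{-\alpha}$ now give
$$a+ud\ge\Big(\frac{u\alpha}{e}\Big)^\alpha\inf_{x,y>0}\frac{a+bx+cy+dxy}{(xy)^\alpha}.$$
This also holds for $\alpha=0$, $\alpha=1$ and $\alpha>1$, where the infimum is $a$, $d$ and $0$ respectively. By induction, for all $\alpha_{ij}\ge0$,
$$\log\mathcal Z\ge\sum\alpha_{ij}\log\frac{u_{ij}\alpha_{ij}}e+\inf_{x_{ij},y_{ij}>0}\Big\{\log P_B(x,y)-\sum\alpha_{ij}\log(x_{ij}y_{ij})\Big\}.$$

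From $\log t\le t$ we get
$$\alpha_{ij}\log x_{ij}\le\alpha_{ij}\log(x_i\alpha_{ij}/\theta)+\theta x_{ij}/x_i,$$
and the last terms sum to $\theta N$. The same holds for $y$. If $0<\alpha_{ij}\le Kv_{ij}$, then $u_{ij}\theta^2/(e\alpha_{ij})\ge\eta^2$. Writing $x=\eta e^h$ and $y=\eta e^{-k}$, we obtain
$$\log\mathcal Z\ge\inf_{h,k}\Big\{\log P_B(\eta e^h,\eta e^{-k})-\sum\alpha_{ij}(h_i-k_j)\Big\}-2\theta N.$$
The expression in braces is convex in $(h,k)$ and affine in $\alpha$. Maximize over the compact box $0\le\alpha_{ij}\le Kv_{ij}$ and apply Sion's minimax theorem. This gives (3.2). ∎

We combine the two propositions, with $B=Y^\sharp$. Suppose that $\mathcal Z\ge Z_0$ on an event $\mathcal G$ determined by $(Y,L,\omega)$. Since $\mathbf 1_{x\le1}\le3e^{-x}$ and $e^{-x}\le x^{-\theta}$,
$$\mathbb P(|\det Y|^2\le T)\le3\,\mathbb P(\mathcal G^c)+3\big(e^{C\theta N}T/Z_0\big)^\theta.\tag{3.3}$$

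A first consequence, used in Section 6, needs no bound on the deformation.

**Corollary 3.2.** *There is $c=c(\xi)>0$ with the following property. If $X$ is $n\times n$ and all $s_{ij}\ge b^2>0$, then for every deterministic $A$,*
$$\mathbb P\big(|\det(A+X)|\le(cb)^n\big)\le e^{-cn}.$$

*Proof.* Fix a small $\delta$ and take $\theta=\frac14$. With probability $1-Ce^{-cn}$ we have $|L|\le n/4$. In that case split the rows into halves $R_1\supset L$ and $R_2$, and the columns into halves $C_1$ and $C_2\supset L$, with $|R_l|=|C_l|$.

On each $R_l\times C_l$, the set $\mathcal E$ is a random bipartite graph with edge probability $q$. By Hall's theorem and a union bound, it has a perfect matching with probability $1-Ce^{-cn}$. Then $\mathcal Z\ge(b^2/16)^n$, and (3.3) proves the claim for large $n$.

For bounded $n$, reveal the leading principal submatrices in order and use $\inf_a\mathbb P(|\xi-a|\ge\frac12)>0$ for each new diagonal entry. Then decrease $c$. ∎

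## 4. Proof of Theorem 3

Here $C,c$ depend only on $\xi,c_0,z$, while $C_\delta,c_\delta$ may also depend on $\delta$. We take $\delta$ small in terms of $\xi,c_0,z,\varepsilon$, and then $W/\log N$ large in terms of $\delta$. In case (a) we assume $\sum s_{ij}\ge(1-\delta)N$. Put $\delta'=\delta\log(1/\delta)$.

In case (b), partition $[N]$ into consecutive intervals $V_1,V_2,\dots$, called *blocks*, of sizes between $c_0W/4$ and $c_0W/2$. Then $s_{ij}\ge c_0/W$ within a block and between adjacent blocks. Let $S^0$ equal $1/|V_l|$ on $V_l\times V_l$ and $0$ elsewhere.

So in both cases $S\ge cS^0$, where $S^0$ is symmetric and doubly stochastic. In particular $s^0_{ij}\le C/W$ and $W\le CN$.

### 4.1 Parameters

Apply Proposition 2.2 to $Y=X-z$, with $t_{ij}=s_{ij}+|z|^2\mathbf 1_{i=j}$. Set
$$q=\delta^{10},\qquad\theta=\delta,\qquad K=q^{-3},\qquad\eta^2=\theta^3/(4eK),\qquad D=\delta^{-12}.$$
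Note that $\log(1/\eta)\le C\log(1/\delta)$. Choose $\tau\ge1$ with $\mathbb E|\xi|^2\mathbf 1_{|\xi|>\tau}\le\frac\delta2e^{-D}(\delta\eta)^2$, and put
$$\varepsilon_1=\frac{e^{-D}(\delta\eta)^2}{8\tau^2},\qquad R=\frac D{\varepsilon_1^2}.$$
Finally, choose a bounded centered function $\hat\xi$ of $\xi$ with $\mathbb E|\xi-\hat\xi|^2\le\delta e^{-R-D}(\delta\eta)^2$. Then $\mathbb E|\hat\xi|^2\ge1-\delta$. Put $\hat X_{ij}=\sqrt{s_{ij}}\,\hat\xi_{ij}$ and $\hat Y=\hat X-z$.

Call row $i$ *heavy* unless both of the following hold:
$$\sum_j|X_{ij}|^2\mathbf 1_{|\xi_{ij}|>\tau}\le\tfrac12e^{-D}(\delta\eta)^2,\qquad\sum_j|X_{ij}-\hat X_{ij}|^2\le e^{-R-D}(\delta\eta)^2.\tag{4.1}$$
By Markov's inequality, each row is heavy with probability at most $2\delta$. These events are independent.

### 4.2 The regularized determinant

Put $\Phi(B)=\log\det(\eta^2I+BB^*)$. By Cauchy–Binet,
$$e^{\Phi(B)}=\sum_{|I|=|J|}\eta^{2(N-|I|)}|\det B_{I,J}|^2.\tag{4.2}$$
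So $\Phi$ does not increase when rows or columns are set to zero. Nor does it increase when a block triangular matrix is replaced by its block diagonal part, since each minor is then unchanged or becomes zero.

The function $\phi(s)=\log(\eta^2+s^2)$ is $\eta^{-1}$-Lipschitz. Hence $\Phi$ is $\sqrt N/\eta$-Lipschitz in Hilbert–Schmidt norm.

As in [GZ], write $\phi=\phi_1-\phi_2$, where $\phi_1=\phi$ on $[0,\eta]$ and $\phi_1$ continues linearly with slope $1/\eta$. Both $\phi_1$ and $\phi_2$ are convex, nondecreasing and $\eta^{-1}$-Lipschitz. So $\Phi$ is a difference of two convex $\sqrt N/\eta$-Lipschitz functions.

Let $\mathsf m$ be a deterministic matrix with entries bounded by $C_\delta$, and let $\circ$ be the entrywise product. By (T1), the variable $\Psi=\Phi(\mathsf m\circ\hat Y)$ satisfies
$$\mathbb P(|\Psi-\mathbb E\Psi|\ge t)\le Ce^{-c_\delta t^2W/N},\qquad\text{and so}\qquad\log\mathbb Ee^\Psi\le\mathbb E\Psi+C_\delta N/W.\tag{4.3}$$

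A *mask* is a matrix $\mathsf m_{ij}=e^{(k_j-h_i)/2}\mathbf 1_{i\sim j}$. Here $h_i,k_j\in\delta\mathbb Z\cap[-R-D,R+D]$, and $i\sim j$ means that $i,j$ lie in the same part of a given partition of a subset of $[N]$. There are at most $(C_\delta N)^N$ masks.

### 4.3 The good event

Let $\mathcal O=\{i:(i,i)\in\mathcal E\}$.

**Lemma 4.1.** *With probability at least $1-e^{-c_\delta W}$, all of the following hold.*

* **(G1)** *$|L|\le4\delta N$, at most $4\delta N$ rows are heavy, and $\sum_{j\in L}(s_{ij}+s_{ji})\le8\delta$ for all $i$.*
* **(G2)** *There is a nonnegative matrix $(p_{ij})$ with $p_{ij}\le Cq^{-2}s^0_{ij}$, supported on pairs with $(i,j),(j,i)\in\mathcal E$. Its row sums are $1$ outside $\mathcal O$ and $0$ on $\mathcal O$. Its column sums are at most $1-q/4$.*
* **(G3)** *For all $x,y\in\mathbb R^N$, the set $\mathcal A=\{(i,j):x_i<y_j\}\setminus(L\times L)$ satisfies $s(\mathcal A)\le\frac2qs(\mathcal A\cap\mathcal E)+\varepsilon_1N$.*
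* **(G4)** *In case (b), for all $A,B\subset[N]$,*
$$s(A\times B)\le\tfrac2q\,s\big((A\times B)\cap\mathcal E\big)+C\delta\big(s(A\times B)+s(A^c\times B^c)\big).$$
* **(G5)** *For every mask $\mathsf m$, $\ \Phi(\mathsf m\circ\hat Y)\ge\log\mathbb Ee^{\Phi(\mathsf m\circ\hat Y)}-\delta N$.*

*Proof.* (G1) follows from Chernoff's bound. (G5) follows from (4.3) and a union bound, since each mask fails with probability at most $Ce^{-c_\delta NW}$.

(G2). For $i\ne j$, let $\chi_{ij}$ equal $0$, $\frac1{1-\lambda}$ or $\frac{1-2\lambda}{(1-\lambda)^2}$, according as two, one or none of $i,j$ lie in $L$. Put
$$\hat s_{ij}=q^{-2}s^0_{ij}\,\omega_{ij}\omega_{ji}\chi_{ij}\quad(i\ne j),\qquad \hat s_{ii}=0.$$
This matrix is symmetric.

Fix $i$ and condition on whether $i\in L$. In either case $\mathbb E\chi_{ij}=1$ and $\mathbb E\chi_{ij}\mathbf 1_{j\in\mathcal O}\ge0.9q$. The pairs $(\hat s_{ij},\mathbf 1_{j\in\mathcal O})$, $j\neq i$, are independent. By Hoeffding's inequality and a union bound, with the required probability,
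$$\Big|\sum_j\hat s_{ij}-1\Big|\le\frac q8,\qquad\sum_{j\in\mathcal O}\hat s_{ij}\ge\frac q2\qquad\text{for all }i.$$
Put $p_{ij}=\mathbf 1_{i\notin\mathcal O}\,\hat s_{ij}/\sum_l\hat s_{il}$. By symmetry of $\hat s$, the column sums are at most $(1-3q/8)/(1-q/8)\le1-q/4$.

(G3). Condition on $L$. For a fixed set $\mathcal A$ disjoint from $L\times L$, Chernoff's bound gives
$$\mathbb P\big(s(\mathcal A\cap\mathcal E)<\tfrac q2s(\mathcal A)\big)\le e^{-qWs(\mathcal A)/8}.\tag{4.4}$$
At most $(2N)^{2N}$ sets occur in (G3), and only those with $s(\mathcal A)\ge\varepsilon_1N$ matter. A union bound proves (G3).

(G4). For a union $V$ of blocks, let $b(V)$ count the adjacent pairs of blocks with exactly one member in $V$. Then $s(V\times V^c)\ge cWb(V)$, and at most $2N^b$ unions have $b(V)=b$. By Chernoff's bound and a union bound, we may assume that
$$s((V\cap L)\times V^c)\le4\delta\,s(V\times V^c)\qquad\text{for all such }V.\tag{4.5}$$

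Given $A,B$, put $\Gamma=s(A\times B)+s(A^c\times B^c)$. Let $a_l$ and $b_l$ be the densities of $A$ and $B^c$ in $V_l$. Let $V$ be the union of the blocks with $a_l+b_l\ge1$. We have
$$a(1-b)+(1-a)b\ge\tfrac12\min(a+b,\,2-a-b)\qquad(a,b\in[0,1]).$$
Counting only the positions inside blocks therefore gives
$$n_0:=|A\triangle V|+|B^c\triangle V|\le C\Gamma.$$
Hence $s(V\times V^c)\le s(A\times B)+n_0\le C\Gamma$, and so $b(V)\le C\Gamma$. By (G1) and (4.5),
$$s\big((A\times B)\cap(L\times L)\big)\le s((V\cap L)\times V^c)+8\delta n_0\le C\delta\Gamma.$$

It remains to treat $\mathcal A=(A\times B)\setminus(L\times L)$ when $s(\mathcal A)\ge\delta\Gamma$. If $n_0+b(V)=0$, then $A\times B$ is empty. For $n\ge1$, at most $2(3N)^n$ pairs $(A,B)$ have $n_0+b(V)=n$, and each has $\Gamma\ge cn$. By (4.4), each such pair fails with probability at most $e^{-c_\delta Wn}$. Summing over $n$ proves (G4). ∎

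### 4.4 A lower bound for every scaling

Fix an outcome satisfying (G1)–(G5). For $h,k\in\mathbb R^N$ put
$$\nabla_{ij}=h_i-k_j,\qquad d_i=\nabla_{ii},\qquad\Lambda=\sum_id_i,\qquad\Pi=K\sum_{(i,j)\in\mathcal E}t_{ij}\nabla_{ij}^-,$$
and $Y^{h,k}_{ij}=e^{-\nabla_{ij}/2}Y^\sharp_{ij}$. By (4.2),
$$\log P_{Y^\sharp}(\eta e^h,\eta e^{-k})=\Lambda+\Phi(Y^{h,k}).$$

**Lemma 4.2.** *For all $h,k\in\mathbb R^N$,*
$$\Lambda+\Phi(Y^{h,k})+\Pi\ge2NU(z)-C\delta'N.$$

*Proof.* Round $h$ up and $k$ down to $\delta\mathbb Z$. This does not increase $\Pi$, and it increases $\log P_{Y^\sharp}$ by at most $2\delta N$. So assume $h,k\in(\delta\mathbb Z)^N$.

We may also assume that the left side is at most $2NU(z)$. Since $\Phi\ge2N\log\eta$, this gives
$$\Lambda+\Pi\le CN\log(1/\delta).\tag{4.6}$$

**Step 1: $d$ is bounded outside a small set.** The identity $d_i+d_j=\nabla_{ij}+\nabla_{ji}$ and (G2) give
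$$d_i^-\le\sum_jp_{ij}d_j^++\sigma_i,\tag{4.7}$$
where $\sigma_i=\sum_jp_{ij}(\nabla_{ij}^-+\nabla_{ji}^-)$ for $i\notin\mathcal O$, and $\sigma_i=d_i^-$ for $i\in\mathcal O$. Because $t_{ii}\ge|z|^2>0$ and $K=q^{-3}$,
$$\sum_i\sigma_i\le Cq^{-2}\,\Pi/K\le\Pi/4.$$

Summing (4.7) gives $\sum d_i^-\le(1-q/4)\sum d_i^++\Pi/4$. Equivalently, $\frac q4\sum d_i^+\le\Lambda+\Pi/4$. In particular $\Lambda\ge-\Pi/4$. With (4.6), we obtain
$$|\Lambda|+\Pi\le CN\log(1/\delta),\qquad\sum_i|d_i|\le Cq^{-1}N\log(1/\delta)\le\delta DN.\tag{4.8}$$

Let $\mathcal B_0$ consist of $L$, the heavy rows, and the indices with $|d_i|>D$. Form $\mathcal B$ by adding the indices of the $|\mathcal B_0|$ largest positive values of $d$, or all positive values if there are fewer. Now sum (4.7) over $\mathcal B_0$. The resulting coefficients of the $d_j^+$ are at most $1$, and their total is at most $|\mathcal B_0|$. Therefore
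$$|\mathcal B|\le C\delta N,\qquad\sum_{i\in\mathcal B}d_i\ge-\Pi/4.\tag{4.9}$$

**Step 2: $h$ varies little along most edges.** In case (b), apply (G4) to $A=\{i:h_i\le t\}$ and $B=\{j:k_j>t\}$, and integrate over $t\in\mathbb R$. This gives
$$\sum s_{ij}\nabla_{ij}^-\le\frac{2\Pi}{qK}+C\delta\sum s_{ij}|\nabla_{ij}|.$$
Double stochasticity gives $\sum s_{ij}|\nabla_{ij}|=\Lambda+2\sum s_{ij}\nabla_{ij}^-$. So, in case (b),
$$\sum s_{ij}\nabla^-_{ij}\le\Pi/4+C\delta'N,\qquad\sum s_{ij}|\nabla_{ij}|\le CN\log(1/\delta).\tag{4.10}$$

Put $D_1=D/\varepsilon_1$. We claim that in both cases
$$s\big(\{(i,j):i,j\notin\mathcal B,\ |h_i-h_j|>D_1\}\big)\le3\varepsilon_1N.\tag{4.11}$$
For $j\notin\mathcal B$, the number $\nabla_{ij}=h_i-h_j+d_j$ is within $D$ of $h_i-h_j$. In case (b), the claim therefore follows from (4.10) and Markov's inequality. In case (a), the pairs with $h_i-h_j<-D_1$ have $\nabla_{ij}<-D_1/2$. By (G3) and (4.8), their weight is at most $\Pi/D_1+\varepsilon_1N\le\frac32\varepsilon_1N$. Symmetry of $S$ then gives (4.11).

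Cut $\mathbb R$ into intervals of length $R$, with a uniformly random offset. Partition $\mathcal B^c$ into *levels* according to the interval that contains $h_i$. A pair with $|h_i-h_j|\le D_1$ is separated with probability at most $D_1/R=\varepsilon_1$. So we can fix an offset for which the pairs in different levels have total weight at most $4\varepsilon_1N$.

Write $i\sim j$ if $i,j\notin\mathcal B$ lie in the same level, and put $s^\circ_{ij}=s_{ij}\mathbf 1_{i\sim j}$. Then
$$\sum s^\circ_{ij}\ge(1-C\delta)N.\tag{4.12}$$

**Step 3: reduction to a mask.** Put $\mathsf m_{ij}=e^{-\nabla_{ij}/2}\mathbf 1_{i\sim j}$. On each level, subtract the minimum of $h$ on that level from both $h$ and $k$. This shows that $\mathsf m$ is a mask, and that $\mathsf m_{ij}^2\le e^{R+D}$. We change $Y^{h,k}$ in four stages.

1. Set the rows and columns in $\mathcal B$ to zero. This does not increase $\Phi$. On the remaining entries $Y^\sharp=Y$.
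2. Delete the entries $(i,j)$ for which $i$ is in a higher level than $j$. They have $\nabla_{ij}\ge-D$. By (4.1), their squared Hilbert–Schmidt norm is at most
$$e^D\big(4\varepsilon_1\tau^2+\tfrac12e^{-D}(\delta\eta)^2\big)N=(\delta\eta)^2N.$$
So $\Phi$ changes by at most $\delta N$.
3. The matrix is now block triangular. Its entries between levels may be huge, but passing to the block diagonal part $\mathsf m\circ Y$ does not increase $\Phi$.
4. Replace $Y$ by $\hat Y$. By (4.1), $\Phi$ changes by at most $\delta N$.

Together with (G5), this gives
$$\Phi(Y^{h,k})\ge\log\mathbb Ee^{\Phi(\mathsf m\circ\hat Y)}-3\delta N,\tag{4.13}$$
where the expectation is taken with $\mathsf m$ held fixed.

**Step 4: the permanent.** The entries of $\hat Y$ are independent, and centered off the diagonal. So distinct terms in the expansion of a minor are orthogonal. Put $Q=S^\circ+|z|^2I_{\mathcal B^c}$, where $I_E$ is the diagonal indicator matrix of a set $E$. By (4.2),
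$$e^\Lambda\,\mathbb Ee^{\Phi(\mathsf m\circ\hat Y)}\ge(1-\delta)^N\sum_{|I|=|J|}\operatorname{per}(Q_{I,J})\prod_{i\notin I}\eta e^{h_i}\prod_{j\notin J}\eta e^{-k_j}.$$
Let $g$ be any nonnegative matrix with row sums at most $1$. Its square submatrices have permanent at most $1$. So the last sum is at least $\operatorname{per}Q'$, where
$$Q'_{ij}=Q_{ij}+\eta^2g_{ij}e^{\nabla_{ij}}.$$

Put $r=\min(|z|^2,1)$. We apply (T3) to $Q'$ with
$$f=(1-r)S^\circ+\operatorname{diag}(r_i)+g.$$
Here $r_i=0$ on $\mathcal B$, and the other choices are as follows.

* In case (a), $g=I_{\mathcal B}$, and $r_i=1-(1-r)\sum_js^\circ_{ij}$ for $i\notin\mathcal B$.
* In case (b), $g=(1-r)(S-S^\circ)+rI_{\mathcal B}$, and $r_i=r$ for $i\notin\mathcal B$.

In both cases $f$ is doubly stochastic. By (4.9), (4.10) and (4.12),
$$\sum_{i,j} g_{ij}+\sum_i\big(|r_i-r|+|f_{ii}-r|\big)\le C\delta N,\qquad\sum_{i,j} g_{ij}\nabla_{ij}\ge-\Pi/4-C\delta'N.$$

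Apply the log-sum inequality to the three summands of each entry of $f$ and $Q'$. Off the diagonal, use $(1-f)\log(1-f)\ge-f$. Then (T3) gives
$$\begin{aligned}\log\operatorname{per}Q'\ge{}&-(1-r)\log(1-r)\sum_{i,j} s^\circ_{ij}+\sum_i r_i\log\frac{|z|^2}{r_i}+\sum_{i,j} g_{ij}(\nabla_{ij}+2\log\eta)\\&+\sum_i\big[(1-f_{ii})\log(1-f_{ii})-(1-f_{ii})\big].\end{aligned}$$
The function $x\log x$ has a concave modulus of continuity of order $t\log(1/t)$ on $[0,1]$. So replacing every $r_i$ and $f_{ii}$ by $r$ costs at most $C\delta'N$. Hence
$$\log\operatorname{per}Q'\ge N\Big[r\log\frac{|z|^2}r-(1-r)\Big]-\frac\Pi4-C\delta'N=2NU(z)-\frac\Pi4-C\delta'N.$$
Together with (4.13), this proves the lemma. ∎

Since $v\ge t$ on $\mathcal E$, Lemma 4.2 and (3.2) give $\log\mathcal Z\ge2NU(z)-C\delta'N$ on the good event. Apply (3.3) with $T=e^{2N(U(z)-\varepsilon)}$. For small $\delta$, the probability in Theorem 3 is at most $3e^{-c_\delta W}+3e^{-\delta\varepsilon N}$. Since $W\le CN$, Theorem 3 follows. ∎

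## 5. Proof of Theorem 1

Put $u_N(z)=N^{-1}\log|\det(X-z)|$. We need the following upper bound, valid for every doubly stochastic profile with $W\to\infty$:
$$\mathbb E|\det(X-z)|^2=\operatorname{per}(S+|z|^2I)\le e^{2NU(z)+o(N)}.\tag{5.1}$$

This is proved in [HS, Section 2]; we recall the argument. The permanent does not depend on $\xi$, so take random signs. For each fixed $\eta>0$, (4.3) bounds its logarithm by $\mathbb E\Phi(X-z)+o(N)$. In the expected normalized trace of a word in $X$ and $X^*$, only doubled trees survive as $W\to\infty$. Each has weight $1$ by double stochasticity. So the mean singular value distribution of $X-z$ has the same limit $\nu_z$ as in the iid case, and $\int\log s\,d\nu_z(s)=U(z)$; see [BC]. Letting $\eta\downarrow0$ proves (5.1).

Fix $z\neq0$. Theorem 3 (with $S^0=S$ in case (a)) bounds the lower tail of $u_N(z)$. Markov's inequality and (5.1) bound the upper tail. Both bounds are summable in $N$, so $u_N(z)\to U(z)$ almost surely. By Fubini's theorem, almost surely $u_N\to U$ almost everywhere.

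Let $\nu$ be the uniform probability measure on any fixed disk. The functions $z\mapsto\log|z-\lambda|-\log^+|\lambda|$ are bounded in $L^2(\nu)$, uniformly in $\lambda\in\mathbb C$. So $u_N-a_N$ is bounded in $L^2(\nu)$ for suitable constants $a_N$. Almost everywhere convergence forces $a_N$ to be bounded. Thus $u_N$ is bounded in $L^2(\nu)$, and $u_N\to U$ in $L^1(\nu)$.

Since $\mu_X=\frac1{2\pi}\Delta u_N$ as distributions, the circular law follows. ∎

## 6. Proof of Theorem 2

If $N\le w^{10}$, Theorem 1 applies. Passing to subsequences, we may assume $N>w^{10}$.

For $I\subset[N]$ put $D(I)=\det(X_{I,I}-z)$. For almost every $z$, all these determinants are almost surely nonzero. We consider only such $z\neq0$.

Let $\bar{\mathbb E}$ denote expectation over both $X$ and $z\sim\nu$, with $\nu$ as above. It suffices to prove $\bar{\mathbb E}|u_N-U|\to0$. Put $\ell(I)=\log|D(I)|-|I|U(z)$. We use three estimates.

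*Segments.* Let $I\subset[1,N-w]$ be an interval with $w^2\le|I|\le w^4$. Its profile is symmetric and has total mass at least $|I|-2w$. It dominates a constant multiple of a flat block diagonal doubly stochastic matrix. So Theorem 3(a) gives, for fixed $z,\varepsilon$ and large $w$,
$$\mathbb P(\ell(I)\le-\varepsilon|I|)\le e^{-c(z,\varepsilon)w}.\tag{6.1}$$

*Junctions.* Let $J$ be an interval with $w\le|J|\le2w$, and let $I$ be any set disjoint from $J$. Cut $J$ into intervals of lengths between $c_0w/3$ and $c_0w$. Add them to $I$ one at a time, applying Corollary 3.2 to each Schur complement. This gives, uniformly in $z$,
$$\mathbb P\big(|D(I\cup J)|\le w^{-Cw}|D(I)|\big)\le e^{-cw}.\tag{6.2}$$

*Integrability.* The eigenvalues of $X_{I,I}$ satisfy $\sum|\lambda_j|\le|I|^{1/2}\|X_{I,I}\|_{\rm HS}$. Hence
$$\bar{\mathbb E}\,\ell(I)^2\le C|I|^2.\tag{6.3}$$
With (5.1), this already gives $\bar{\mathbb E}(u_N-U)^+\to0$.

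### 6.1 Cases (i) and (ii)

It remains to prove $\bar{\mathbb E}\ell([N])\ge-o(N)$.

Start with the interval $[1,N-w]$. Split every interval $I$ longer than $w^3$ as $I_1\cup J\cup I_2$, where $J$ is central and has length $w$. Continue with $I_1$ and $I_2$. The final intervals have lengths between $w^2$ and $w^3$. By (6.1) and (6.3), their total contribution $\sum\bar{\mathbb E}\ell(I)$ is at least $-o(N)$.

For each split put $\Delta(I)=\ell(I)-\ell(I_1)-\ell(I_2)$. Since $D(I_1\cup I_2)=D(I_1)D(I_2)$, estimates (6.2) and (6.3) and Cauchy–Schwarz give
$$\bar{\mathbb E}\Delta(I)\ge-Cw\log w-Ce^{-cw/2}|I|.\tag{6.4}$$
The same bound, with $|I|=N$, holds for $\ell([N])-\ell([1,N-w])$.

There are at most $N/w^2$ splits, so the first terms in (6.4) sum to $o(N)$. The second terms sum to at most $CNe^{-cw/2}$ in each generation. There are at most $\log_2N$ generations, which proves case (i).

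In case (ii), call $x$ a *cut* if $X_{ij}=X_{ji}=0$ for all $i\le x<j$ in $[1,N-w]$. This has probability at least $\mathbb P(\xi=0)^{2w^2}$, and these events are independent for positions at least $w$ apart.

Suppose $n=|I|\ge e^{C_1w^2}$, with $C_1$ large. With probability at least $1-1/n$, there are cuts within distance $\sqrt n$ on both sides of $J$. Determinants factor at a cut. So on this event $\Delta(I)=\Delta(I')$, where $I'$ is the $\sqrt n$-neighborhood of $J$, split at the same $J$. By (6.3),
$$|\bar{\mathbb E}\Delta(I)|\le C\sqrt n.$$
Summing a geometric series, these long intervals contribute $o(N)$ in total. Only $O(w^2)$ generations remain, and $w^2e^{-cw/2}\to0$. This proves case (ii).

### 6.2 Case (iii)

Fix $z$ and $\varepsilon>0$; constants may now depend on them. By (5.1) and (6.3), it suffices to show that $u_N(z)\ge U(z)-5\varepsilon$ with probability tending to $1$.

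Put $T=\lfloor N/w\rfloor-1$ and $J_t=((t-1)w,tw]$. With $Y=X-z$, set
$$A_t=Y_{J_t,J_t},\qquad B_t=Y_{J_t,J_{t+1}},\qquad C_t=Y_{J_{t+1},J_t},\qquad D_t=D([1,tw]).$$
The matrices $B_t$ and $C_t$ are triangular, with almost surely nonzero diagonals. For $t\le T$, block elimination gives
$$D_t=D_{t-1}\det(A_t-M_{t-1}),\qquad M_t=C_t(A_t-M_{t-1})^{-1}B_t,$$
with $D_0=1$ and $M_0=0$.

For a $w\times w$ matrix $M$ with singular values $s_l(M)$, put
$$[M]=\prod_l\max(1,s_l(M))=\max_{0\le l\le w}\|{\wedge}^lM\|.$$
Define $\mathcal N_t=|D_t|\,[M_t]$. Then $\mathcal N_t\ge|D_t|$ and $\mathcal N_0=1$.

*The quantity $\mathcal N_t$ cannot drop quickly.* We have
$$[MM']\le[M][M'],\qquad [M^{-1}]=[M]/|\det M|,\qquad [M]\le(1+\|A\|)^w[A-M].$$
Apply these to $(A_t-M_{t-1})^{-1}=C_t^{-1}M_tB_t^{-1}$. This gives $\mathcal N_t\ge e^{-\zeta_t}\mathcal N_{t-1}$, where
$$\zeta_t=3w\log(1+\|A_t\|+\|B_t\|+\|C_t\|)+\log^-|\det B_t|+\log^-|\det C_t|.$$
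The first term has $L^2$ norm $O(w\log w)$. The other two are at most $Cw\log w$ plus a sum of $2w$ copies of the integrable variable $\log^-|\xi|$. Hence
$$\mathbb E\zeta_t\le Cw\log w,\qquad\sup_{\mathbb P(\mathcal A)\le e^{-cw}}\mathbb E\,\zeta_t\mathbf 1_{\mathcal A}=o(w),\tag{6.5}$$
uniformly in $t$, for any fixed $c>0$.

*The determinant catches up with $\mathcal N_t$.* We claim that, conditionally on $(A_l,B_l,C_l)_{l<t}$,
$$|D_t|\ge w^{-Cw}\mathcal N_{t-1}\tag{6.6}$$
with probability at least $c$.

Write $M=M_{t-1}$. Choose a square submatrix $M_{I,J}$, possibly empty, that maximizes $w^{-3|I|}|\det M_{I,J}|$. Then $|\det M_{I,J}|\ge w^{-Cw}[M]$. By Cramer's rule and maximality, $\|M_{I,J}^{-1}\|\le w^{-2}$.

With probability $1-O(1/w)$ we have $\|(A_t)_{I,J}\|\le w$. In that case
$$|\det(A_t-M)_{I,J}|\ge(1-1/w)^w|\det M_{I,J}|.$$
If $|I|<w$, apply Corollary 3.2 to the Schur complement on $I^c\times J^c$, whose random entries have not yet been used. Its determinant has modulus at least $w^{-Cw}$ with probability at least $1-e^{-c}$. This proves the claim.

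*Epochs.* Partition $(0,T]$ into *epochs* $(t_0,t_1]$ with $n=t_1-t_0\in[w^2,2w^2]$. Call an epoch *good* if both of the following hold:

* (6.6) holds for some $t\in(t_0,t_0+w]$;
* $|D_{t_1}|\ge|D_t|\,e^{nw(U(z)-2\varepsilon)}$ for every $t\in(t_0,t_0+w]$.

The first condition fails with probability at most $(1-c)^w$. For the second, apply (6.1) to $J_{t+2}\cup\dots\cup J_{t_1}$ and (6.2) to the junction $J_{t+1}$, and take a union bound over $t$. So each epoch is good with probability at least $1-e^{-cw}$.

For an epoch, put
$$\Xi=\sum_{t_0<t\le t_0+w}\zeta_t+\mathbf 1_{\{\text{not good}\}}\sum_{t_0<t\le t_1}\big(\zeta_t+w|U(z)|\big).$$
By (6.5), $\mathbb E\Xi=o(nw)$. For large $w$, every epoch satisfies
$$\log\mathcal N_{t_1}\ge\log\mathcal N_{t_0}+nw(U(z)-3\varepsilon)-\Xi.$$
For a good epoch, the same holds with $|D_{t_1}|$ in place of $\mathcal N_{t_1}$.

The last epoch is good with probability $1-o(1)$. Summing over epochs and applying Markov's inequality to the sum of the $\Xi$, we get
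$$\log|D_T|\ge N(U(z)-4\varepsilon)$$
with probability $1-o(1)$. Finally, (6.2) with $J=(Tw,N]$ closes the ring and gives $u_N(z)\ge U(z)-5\varepsilon$ with probability $1-o(1)$. This proves Theorem 2. ∎
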